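\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hp}{\overline{\mathbb{H}}}

\begin{document}

\title[Koras-Russell threefolds of the third kind]{Koras-Russell threefolds of the third kind\\are not biholomorphic to $\C^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no Koras-Russell threefold of the third kind is biholomorphic, or even symplectomorphic, to $\C^3$. More precisely, a Koras-Russell threefold which is symplectomorphic to $\C^3$ belongs to one of two explicit families. The main step is the construction of an exact Lagrangian immersion of $S^2\times S^1$ whose holomorphic discs and teardrops are all ruled out by a winding number.
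\end{abstract}

\maketitle

\section{Introduction}

Koras-Russell threefolds arose in the proof that algebraic $\C^\times$-actions on $\C^3$ are linearizable \cite{KR,KKMR}. They are smooth contractible affine threefolds with a hyperbolic $\C^\times$-action, and they are diffeomorphic to $\R^6$. Kaliman and Makar-Limanov \cite{KML} showed that none of them is isomorphic to $\C^3$ as a variety. (We do not count the linear actions on $\C^3$ among them.)

Their complex-analytic structure is less well understood. It is a long-standing question whether one of them is biholomorphic to $\C^3$; see the surveys \cite{Ka,KK}. Such a threefold would give a non-linearizable holomorphic $\C^\times$-action on $\C^3$, one dimension below the examples of Derksen and Kutzschebauch \cite{DK}.

The threefolds are divided into three kinds. Up to equivariant isomorphism, those of the first and the second kind are the hypersurfaces
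\begin{align}
x+x^dy+z^a+t^b&=0, \label{first}\\
x+y(x^d+z^a)^l+t^b&=0 \label{second}
\end{align}
in $\C^4$, where $a,b,d\geq 2$ and $l\geq 1$ satisfy some coprimality conditions. All the others are of the third kind. This is the general case: it involves polynomial automorphisms of the plane of arbitrary length, together with continuous parameters.

Symplectic topology gives an approach to the question, since biholomorphic affine varieties are symplectomorphic \cite{EG}. Seidel and Smith \cite{SS} distinguished contractible varieties from $\C^n$ by means of a Lagrangian torus. McLean \cite{McL} proved that a variety symplectomorphic to $\C^n$ is covered by polynomial curves, which excludes the threefolds of non-negative logarithmic Kodaira dimension. In the opposite direction, Casals and Murphy \cite{CM} proved that the cubic $x+x^2y+z^2+t^3=0$ is Stein deformation equivalent to $\C^3$. Recently Auroux, Bai and Pomerleano \cite{ABP} used a non-displaceable \emph{immersed} Lagrangian to show that the suspension of the tom Dieck-Petrie surface is not biholomorphic to $\C^4$. They conjectured the analogous statement for $x+y(x^2+z^3)+t^2=0$ and for its suspension.

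This paper settles the question for the whole third kind. The main result is Theorem \ref{main}, which can be stated briefly as follows.

\begin{theorem}[Restatement of Theorem \ref{main}] \label{intro_main}
A Koras-Russell threefold which is biholomorphic or symplectomorphic to $\C^3$ is of the form \eqref{first}, or of the form \eqref{second} with $l\geq 2$. In particular it is not of the third kind.
\end{theorem}

This includes infinitely many threefolds about which McLean's theorem says nothing. For example, let $b,m\geq 3$ be odd and coprime. The Koras-Russell threefold
$$x+x^2y^m+z^2+t^b=0$$
is covered by polynomial curves, because the fibers of $y$ are $A_{b-1}$ Milnor fibers and one plane. It is of the third kind: its weights at the fixed point are $(-2b,mb,2m)$, whereas for \eqref{first} and \eqref{second} one of the positive weights divides the negative one.

To prove the theorem we attach to each threefold $X$ a positive integer, its depth. In depth one the fiber $\{y=1\}$ contains Lagrangian spheres. Sweeping out such a sphere by the circle action gives an exact Lagrangian immersion of $S^2\times S^1$ into $X$. It becomes embedded in a cyclic cover of $X-\{y=0\}$, so every holomorphic disc or teardrop has to meet the divisor $\{y=0\}$. This forces a certain invariant function to wind many times along the boundary. We choose the sphere in a sector so narrow that this cannot happen, and Gromov's argument \cite{Gr} then shows that the Lagrangian is non-displaceable. The idea of using immersed Lagrangians for this problem is due to \cite{ABP}. In higher depth a degree estimate shows that only the threefolds \eqref{second} can be covered by polynomial curves, and McLean's theorem applies.

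Section \ref{KR} reviews the threefolds and the symplectic tools. Section \ref{Lag} constructs the Lagrangians, in any dimension. Section \ref{main_section} proves Theorem \ref{intro_main} and ends with some higher-dimensional consequences.

\begin{remark}
We do not decide whether the threefolds \eqref{first}, or \eqref{second} with $l\geq 2$, are biholomorphic to $\C^3$. By \cite{CM}, the symplectic statement cannot hold without exceptions.
\end{remark}

\section{Koras-Russell threefolds} \label{KR}

\subsection{A review of the construction} \label{review}
On a variety with a $\C^\times$-action, a regular function $g$ is homogeneous of weight $\ell$ if $g(\lambda\cdot p)=\lambda^\ell g(p)$. There will always be a distinguished function $y$ of negative weight $-N$. We write
$$w(g):=\ell/N$$
for the normalized weight, so that $w(y)=-1$.

By the construction of Koras and Russell (\cite{KR}; see also \cite{KML,Ka}), each of their threefolds is a smooth hypersurface
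\begin{equation} \label{KR_eq}
X=\{t^b=G(x,y,z^a)\}\subset\C^4, \qquad a,b\geq 2,
\end{equation}
where $G\in\C[x,y,\xi]$ has the following properties.
\begin{enumerate}
\item $G$ is homogeneous for weights with $w(y)=-1$ and $w(x),w(\xi)>0$, and $w(G)=w(x)$.
\item $f(x,\xi):=G(x,1,\xi)$ is the reduced equation of a curve isomorphic to $\C$.
\item $f(x,0)$ vanishes at $x=0$ and has at least two roots, all of them simple.
\end{enumerate}
The action on $X$ has $w(z)=w(\xi)/a$ and $w(t)=w(x)/b$. Contractibility imposes further arithmetic conditions, which we will not need. By the Abhyankar-Moh-Suzuki theorem \cite{AM,Su}, $f$ is a coordinate, that is, a component of a polynomial automorphism of $\C^2$.

Call a non-zero $g\in\C[x,\xi]$ semi-invariant if the normalized weights of its monomials are congruent modulo $\Z$, and let $\nu(g)$ be the least of these weights. Multiplying the monomials by non-negative powers of $y$ gives a unique homogeneous $\hat g\in\C[x,y,\xi]$ with $\hat g|_{y=1}=g$ and $w(\hat g)=\nu(g)$. Since $f$ contains the monomial $x$, we have $\nu(f)=w(x)$ and $\hat f=G$.

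\subsection{Classification by depth}
We use a standard consequence of the Jung-van der Kulk theorem (see \cite{vdE}). Let $g\in\C[p,q]$ be a coordinate, with $D=\deg_qg$ and $E=\deg_pg$, and suppose $1\leq D\leq E$. Then $D$ divides $E$, and
\begin{equation} \label{Jung}
g=c\,(q+c'p^{E/D})^D+\sum_{i/E+j/D<1}c_{ij}\,p^iq^j, \qquad cc'\neq 0.
\end{equation}

\begin{prop} \label{chain}
After rescaling $t$, there are $k\geq 1$ and semi-invariant polynomials $f_0,\ldots,f_{k+1}$, vanishing at the origin, such that
$$f_0=\xi,\qquad f_1\in x+\C[\xi],\qquad f_{k+1}=f,$$
and
\begin{equation} \label{recursion}
f_{i+1}=f_{i-1}+P_i(f_i),\qquad P_i(0)=0,\qquad d_i:=\deg P_i\geq 2
\end{equation}
for $i=1,\ldots,k$. The positive numbers $w_i:=\nu(f_i)$ satisfy
\begin{equation} \label{congruence}
w_{i+1}\equiv w_{i-1}\equiv jw_i \pmod{\Z}
\end{equation}
for every exponent $j$ occurring in $P_i$.
\end{prop}

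\begin{proof}
Let $(p,q)$ be a coordinate system of semi-invariants vanishing at the origin. Put $D=\deg_qf$ and $E=\deg_pf$, and suppose $D\geq 1$. If $E\geq D$, replace $q$ by $q+c'p^{E/D}$ as in \eqref{Jung}. This lowers $E$ and preserves $D$. Both $q^D$ and $q^{D-1}p^{E/D}$ occur in the semi-invariant $f$, so $q$ and $p^{E/D}$ have the same weight modulo $\Z$, and the new $q$ is semi-invariant. Repeat this until $E<D$, and call the whole process a reduction. The exponents $E/D$ used in a reduction are strictly decreasing.

Reducing $(\xi,x)$ gives $(f_0,f_1)$. Suppose $(f_{i-1},f_i)$ is reduced. If $E=0$, then the coordinate $f$ is a polynomial in $f_i$, hence a constant multiple of $f_i$, and we stop. This does not happen for $i=1$, because $\deg_xf\geq 2$. If $E\geq 1$, reduce the pair $(f_i,f_{i-1})$. The first exponent used is $D/E\geq 2$, so the result is a pair $(f_i,f_{i+1})$ satisfying \eqref{recursion} and \eqref{congruence}. The new value of $D$ is $E<D$, so the process ends.
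\end{proof}

We fix such a chain and call $k$ the \emph{depth}. Put $F_i:=\hat f_i(x,y,z^a)$. These are regular functions on $X$ with
$$w(F_i)=w_i,\qquad F_0=z^a,\qquad F_{k+1}=t^b.$$
Since $f_1$ contains the monomial $x$,
\begin{equation} \label{w1}
w_1\leq w(x)=w_{k+1}.
\end{equation}
If equality holds, then $F_1\in x+\C[y,z]$, and $(F_1,y,z,t)$ is a homogeneous coordinate system on $\C^4$.

\subsection{Symplectic invariants}
We write $d^c\phi=-d\phi\circ J$. A smooth affine variety $X$ carries the symplectic form $\omega=dd^c\phi$, where $\phi$ is the squared norm for a closed algebraic embedding in an affine space. The gradient field of $\phi$ is complete. By Eliashberg and Gromov (\cite[1.4.A]{EG}; see also \cite[Chapter 11]{CE}), any two exhausting strictly plurisubharmonic functions with complete gradient fields on a complex manifold define symplectomorphic structures. So the symplectomorphism type of $X$ does not depend on the embedding, and biholomorphic varieties are symplectomorphic.

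We need two obstructions to being symplectomorphic to $\C^n$. The first is the following.

\begin{theorem}[McLean \cite{McL}] \label{McLean}
If a smooth affine variety $X$ is symplectomorphic to $\C^n$, then every point of $X$ lies in the image of a non-constant polynomial map $\C\to X$.
\end{theorem}

In the terminology of \cite[Section 2]{McL}, the ball is $(1,\Lambda)$-uniruled for some $\Lambda$, this property depends only on the symplectomorphism type of the completion, and it implies algebraic $1$-uniruledness.

A compact set is \emph{displaceable} if some compactly supported Hamiltonian isotopy moves it off itself. Every compact subset of $\C^n$ is displaceable, and this gives the second obstruction. Let $\iota:L\to X$ be a Lagrangian immersion of a closed manifold, and let $\Hp$ be the closed upper half-plane. By a \emph{half-plane on $\iota$} we mean a holomorphic map $u:\Hp\to X$, smooth up to the boundary, of finite area and with relatively compact image, together with a continuous $\gamma:\R\to L$ such that $u|_\R=\iota\circ\gamma$. Nothing else is required at infinity, so both discs and teardrops give half-planes.

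\begin{prop} \label{Gromov}
If $\iota(L)$ is displaceable, then there is a non-constant half-plane on $\iota$.
\end{prop}

This is Gromov's argument \cite{Gr} in the form given by Oh \cite{Oh}; for immersions compare Akaho \cite{Ak}. We recall the proof to make clear that it needs no assumption on the self-intersections. The analysis used is that of \cite[Chapter 4 and Appendices A--C]{MS}.

\begin{proof}
Let the compactly supported Hamiltonian $h_t$ displace $\iota(L)$, and put $\|h\|=\int_0^1(\max h_t-\min h_t)\,dt$. Let $\Delta$ be the closed unit disc, and identify $\Delta-\{\pm1\}$ with the strip $\R\times[0,1]$ with coordinates $(s,t)$. Choose a smooth family of functions $\rho_R:\R\to[0,1]$, $R\geq 0$, supported in $[-R-1,R+1]$ and monotone on each side of $0$, such that $\rho_0=0$, and $\rho_R=1$ on $[-R,R]$ for $R\geq 1$. Fix $p_0\in L$. Let $\mathcal M$ be the space of triples $(R,u,\gamma)$, where $u:\Delta\to X$ and $\gamma:\partial\Delta\to L$ satisfy
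$$\partial_su+J\big(\partial_tu-\rho_R(s)X_{h_t}(u)\big)=0,\qquad u|_{\partial\Delta}=\iota\circ\gamma,\qquad \gamma(1)=p_0,$$
and the pair $(u,\gamma)$ is homotopic to a constant pair. Near each boundary point $\gamma$ selects an embedded sheet of $\iota(L)$, so this is an ordinary Lagrangian boundary value problem. Thus $\mathcal M$ is the zero set of a Fredholm section of index one.

Since $\int u^*\omega=0$, the energy $\int|\partial_su|^2$ is at most $\|h\|$. By the maximum principle for $\phi\circ u$, all solutions lie in a fixed compact set. For $R=0$ the only solution is the constant one, and it is regular. For large $R$ there is no solution. Otherwise the energy bound would give paths $u(s,\cdot)$ with $\int_0^1|\partial_tu-X_{h_t}|^2dt\leq\|h\|/2R$, and a subsequence would converge to a Hamiltonian trajectory from $\iota(L)$ to itself.

If $\mathcal M$ were compact, a small perturbation of the section away from $R=0$ would give a compact one-manifold with exactly one boundary point. So $\mathcal M$ is not compact. Because $\iota$ is an immersion of a closed manifold, a bound on $|du|$ gives a bound on $|d\gamma|$. Boundary arcs of a uniform size then lie on single sheets, and the usual elliptic estimates apply. It follows that $\max|du|$ is unbounded on $\mathcal M$.

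Rescale at points where the maximum is attained. By the same estimates a subsequence converges, together with its boundary lifts, to a non-constant holomorphic plane or half-plane with bounded image and area at most $\|h\|$. A plane is excluded by Liouville's theorem.
\end{proof}

\section{Non-displaceable Lagrangians via symplectic reduction} \label{Lag}

In this section $X$ is any smooth affine variety of dimension $n$ with a $\C^\times$-action, and $y$ is a homogeneous function of weight $-N<0$. The fiber $M:=\{y=1\}$ is smooth, and
$$\pi:M\times\C^\times\to X-\{y=0\},\qquad \pi(p,\lambda)=\lambda\cdot p$$
is an unramified covering of degree $N$. All sectors in $\C$ have their vertex at $0$.

\begin{theorem} \label{criterion}
Let $F$ be a homogeneous function on $X$ with $w(F)>0$. Let $D$ be a Jordan domain whose closure lies in an open sector of angle
$$\vartheta<2\pi\min\{w(F),1\},$$
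and put $V=\{p\in M:F(p)\in D\}$. Suppose that $V$ contains a closed embedded Lagrangian $E_0$ which is exact for $d^c\psi_0$, where $\psi_0$ is some strictly plurisubharmonic function on $V$.

Then, for a suitable affine embedding of $X$, there is an exact Lagrangian immersion $\iota:E_0\times S^1\to X$ on which every half-plane is constant. Its image is not displaceable, and $X$ is neither symplectomorphic nor biholomorphic to $\C^n$.
\end{theorem}

The last sentence follows from the previous one by Proposition \ref{Gromov}. We construct $\iota$ in Section \ref{construction} and study its half-planes in Section \ref{halfplanes}. Section \ref{spheres} supplies $E_0$ in the cases we need.

\subsection{The immersed Lagrangian} \label{construction}
Let $\ell=Nw(F)$ be the weight of $F$. The function
$$H:=F^Ny^\ell$$
is invariant, and $H(\pi(p,\lambda))=F(p)^N$. Choose homogeneous generators $g_i$ of $\C[X]$ which include $y$ and $F$, and put
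$$\phi_0=\sum_i|g_i|^2,\qquad \phi=\phi_0+K|H|^2,$$
where $K>0$ will be chosen large. Then $\phi$ is the squared norm for an affine embedding of $X$.

We first carry out the Kempf-Ness reduction \cite{KN} at level zero. Let $p\in M$ with $F(p)\neq 0$. The function $\phi_0(\lambda\cdot p)$ depends only on $\log|\lambda|$. It is strictly convex and proper in this variable, since $y$ and $F$ have weights of opposite signs. Let $\psi(p)>0$ be its minimum, attained at $\log|\lambda|=s(p)$. The functions $\psi$ and $s$ are smooth. At each point of the real hypersurface $Z=\{\log|\lambda|=s(p)\}$, the differentials of $\pi^*\phi_0$ and of $\psi$ agree on the whole tangent space of $M\times\C^\times$. Hence
\begin{equation} \label{reduction}
\pi^*d^c\phi=d^c\big(\psi+K|F|^{2N}\big)\quad\text{along }Z,
\end{equation}
where the right hand side is pulled back from $M$. In the same way, the Levi forms of $\pi^*\phi_0$ and $\psi$ agree on the complex tangent spaces of $Z$. These project isomorphically onto the tangent spaces of $M$, so $\psi$ is strictly plurisubharmonic.

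The function $\psi$ is proper on $\{p\in M:F(p)\in\overline D\}$. Indeed, if $\psi(p)\leq C$, then the minimizing $\lambda$ satisfies $|\lambda|^{-2N}\leq C$ and $|\lambda|^{2\ell}|F(p)|^2\leq C$. So $\lambda$ stays in a compact subset of $\C^\times$, while $\lambda\cdot p$ stays in a compact subset of $X$.

\begin{lemma} \label{transfer}
For large $K$ there is an embedded copy $E\subset V$ of $E_0$ on which $d^c(\psi+K|F|^{2N})$ is exact.
\end{lemma}

\begin{proof}
Solving the Dirichlet problem on $D$ gives a holomorphic function $\Theta$ on $D$ such that $\beta(\zeta)=|\zeta|^{2N}-\operatorname{Re}\Theta(\zeta)$ extends continuously by zero to $\partial D$. By the maximum principle $\beta<0$ in $D$. The function
$$\psi_K=\psi+K\beta\circ F$$
is strictly plurisubharmonic on $V$, and $d^c\psi_K$ differs from $d^c(\psi+K|F|^{2N})$ by an exact form.

Take $K$ so large that $\psi_K<-1$ on $E_0$. Let $c\in(-\frac12,0)$ be a regular value of $\psi_K$, and put $W=\{\psi_K\leq c\}$. On $W$ we have $\beta\circ F\leq c/K$ and $\psi\leq K\max|\beta|$, so $W$ is a compact subset of $V$. Let $\psi''=A(\psi_K+\frac12)$, and let $\psi'$ be a regularized maximum of $\psi_0$ and $\psi''$ (see \cite[Chapter 3]{CE}). It is strictly plurisubharmonic. For large $A$ it equals $\psi_0$ near $E_0$ and $\psi''$ near $\partial W$.

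The convex combinations of $d^c\psi'$ and $d^c\psi''$ are primitives of symplectic forms on $W$, and they agree near $\partial W$. Moser's argument gives a diffeomorphism $\Phi$ of $W$ such that $\Phi^*d^c\psi''-d^c\psi'$ is exact. Take $E=\Phi(E_0)$.
\end{proof}

Now let
$$L=\{(p,\lambda)\in M\times\C^\times:\ p\in E,\ \log|\lambda|=s(p)\}\cong E_0\times S^1,\qquad \iota=\pi|_L.$$
By \eqref{reduction} and Lemma \ref{transfer}, $\iota^*d^c\phi=d\alpha$ for a function $\alpha$ on $L$. Thus $\iota$ is an exact Lagrangian immersion. Note that $L$ itself is embedded in $M\times\C^\times$.

\subsection{Holomorphic half-planes} \label{halfplanes}
Let $(u,\gamma)$ be a half-plane on $\iota$. Let $B_R\subset\Hp$ be the half-disc of radius $R$, and let $C_R$ be its semicircular arc. By the Cauchy-Schwarz inequality,
$$\int_0^\infty\frac{\operatorname{length}(u|_{C_R})^2}{\pi R}\,dR\leq\operatorname{area}(u)<\infty.$$
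So there are $R_j\to\infty$ such that the length of $u|_{C_{R_j}}$ tends to zero.

We claim that $u$ avoids $\{y=0\}$. On $\R$ we have $H\circ u=F(p)^N$, where $p$ is the $E$-component of $\gamma$. Since $F(p)$ stays in $D$, the argument of $H\circ u$ changes by at most $N\vartheta$ between the ends of $[-R_j,R_j]$. Since $|H|$ is bounded below on $\iota(L)$, its change along $C_{R_j}$ tends to zero. For large $j$, the number of zeros of $H\circ u$ in $B_{R_j}$, counted with multiplicity, is therefore at most
$$\frac{N\vartheta}{2\pi}+o(1)<Nw(F)=\ell.$$
But a zero of $y\circ u$ is a zero of $H\circ u$ of order at least $\ell$. This proves the claim.

It follows that $u$ lifts to $\tilde u:\Hp\to M\times\C^\times$. Choose the lift with $\tilde u(0)=\gamma(0)$, so that $\tilde u|_\R=\gamma$. In the metric pulled back by $\pi$, the points $\gamma(R_j)$ and $\gamma(-R_j)$ are joined by the arcs $\tilde u|_{C_{R_j}}$, whose lengths tend to zero. As $L$ is compact and embedded, $\alpha(\gamma(R_j))-\alpha(\gamma(-R_j))\to 0$. By Stokes' theorem,
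$$\int_{B_{R_j}}u^*\omega=\alpha(\gamma(R_j))-\alpha(\gamma(-R_j))+\int_{C_{R_j}}u^*d^c\phi\longrightarrow 0.$$
Hence $u$ is constant. This completes the proof of Theorem \ref{criterion}. \qed

\subsection{Lagrangian spheres in narrow sectors} \label{spheres}

\begin{prop} \label{two_cases}
Suppose that $n\geq 3$ and that $M$ is isomorphic to a regular level set
\begin{equation} \label{split}
\{q_1(\zeta_1)+\cdots+q_n(\zeta_n)=0\}\subset\C^n,
\end{equation}
where the $q_j$ are polynomials of degree at least two and $\zeta_1$ is the restriction of a homogeneous function $F$ on $X$. Assume one of the following.
\begin{enumerate}
\item[(a)] $q_1$ is a monomial of degree $a$, and $a\,w(F)>1$.
\item[(b)] $q_2,\ldots,q_n$ are monomials, $q_1$ has degree $d\geq 3$, and $(d-1)\,w(F)>1$.
\end{enumerate}
Then Theorem \ref{criterion} applies, with $E_0=S^{n-1}$.
\end{prop}

The spheres are vanishing cycles, in the form going back to Pham \cite{Ph}. The next lemma records their position.

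\begin{lemma} \label{sphere}
Give the regular level set \eqref{split} the standard K\"ahler form, and suppose $q_1=\zeta_1^a$. Let $c_j$ be a critical point of $q_j$ for $j\geq 2$, and suppose that $\sigma=\sum_{j\geq2}q_j(c_j)$ is real and positive. Put
$$\Sigma=\{re^{i\theta}:\ 0\leq r\leq\sigma^{1/a},\ |\theta|\leq\pi/a\}.$$
Then there is a compact subset $C$ of \eqref{split} which contains, for every $\epsilon>0$, a Lagrangian sphere $E_\epsilon$ with $\zeta_1(E_\epsilon)$ in the $\epsilon$-neighborhood of $\Sigma$.
\end{lemma}

\begin{proof}
We find arbitrarily small perturbations $\tilde q_j$ of $q_j$, of the same degree, and properly embedded lines $\Gamma_j\subset\C$, with the following property. On $\Gamma_j$ the function $\tau_j=q_j(c_j)-\tilde q_j$ is real and proper, and its only critical point is a non-degenerate minimum with value $0$. Here $c_1=0$.

For $j\geq 2$, adding a generic small linear term makes the critical points of $q_j$ non-degenerate and its critical values distinct. After multiplication by a generic constant close to $1$, the critical values have distinct imaginary parts. Add a small constant so that one of them equals $q_j(c_j)$. Let $\Gamma_j$ be the union of the two lifts of the ray $q_j(c_j)+\R_{\leq 0}$ which start at the corresponding critical point.

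For $j=1$ and small $\delta>0$, take
$$\tilde q_1=\zeta^a-a\delta^{a-1}\zeta+(a-1)\delta^a,\qquad
\Gamma_1=\Big\{re^{i\theta}:\ |\theta|<\frac{\pi}{a},\ r^{a-1}=a\delta^{a-1}\frac{\sin\theta}{\sin a\theta}\Big\}.$$
On $\Gamma_1$ the function $\tilde q_1$ is real and tends to $-\infty$ at both ends. Its only critical point in the sector $|\theta|\leq\pi/a$ is $\delta$, which is non-degenerate with critical value $0$.

The subset $\tilde E=\{\sum\tau_j=\sigma\}$ of $\Gamma_1\times\cdots\times\Gamma_n$ is a smooth $(n-1)$-sphere in $\{\sum\tilde q_j=0\}$. It is isotropic, because it lies in a product of curves. As the perturbations tend to zero, $\tilde E$ stays in a fixed ball and $\zeta_1(\tilde E)$ lies in arbitrarily small neighborhoods of $\Sigma$. Now apply symplectic parallel transport along the linear interpolation from $\sum\tilde q_j$ to $\sum q_j$. On a slightly larger ball these hypersurfaces are regular, and the transporting vector field tends to zero uniformly. So it carries $\tilde E$ to a Lagrangian sphere with the required property.
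\end{proof}

\begin{proof}[Proof of Proposition \ref{two_cases}]
Since $n\geq 3$, every Lagrangian sphere is exact.

(a) The number $\sigma$ is non-zero, since otherwise $(0,c_2,\ldots,c_n)$ would be a singular point of \eqref{split}. After rescaling the equation and $F$, we are in the situation of Lemma \ref{sphere}. Let $\Psi$ be the time-one gradient flow of $\operatorname{Re}\zeta_1$ on $M$. It is a symplectomorphism, being also a Hamiltonian flow of $\pm\operatorname{Im}\zeta_1$. It changes $\zeta_1$ by a non-negative real number. This number is positive on $\{\zeta_1=0\}$, because $\partial/\partial\zeta_1$ is tangent to $M$ there.

Consequently $\zeta_1\circ\Psi$ maps the compact set $C\cap\zeta_1^{-1}(\Sigma)$ into $\{\zeta\neq0:|\arg\zeta|\leq\pi/a\}$. Since $2\pi/a<2\pi\min\{w(F),1\}$, the image lies in a domain $D$ as in Theorem \ref{criterion}. For small $\epsilon$, the sphere $E_0=\Psi(E_\epsilon)$ lies over $D$.

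(b) Regularity of \eqref{split} means that $q_1$ has simple roots. At least $d-1\geq 2$ of them are non-zero, so two non-zero roots lie in a closed sector of angle $2\pi/(d-1)<2\pi\min\{w(F),1\}$. Join them by an embedded arc in a slightly larger open sector, avoiding the other roots. Let $D$ be a thin neighborhood of this arc.

Choose a Riemann map $\zeta$ from $D$ to the unit disc which sends the two roots to $\pm r$, with $0<r<1$. Then $q_1=(\zeta^2-r^2)e^g$ for a holomorphic function $g$ on $D$. Let $a_j=\deg q_j$ for $j\geq 2$. Multiplying $\zeta_j$ by $e^{-g/a_j}$ and by a constant gives a biholomorphism
$$V\cong\{\zeta^2+\zeta_2^{a_2}+\cdots+\zeta_n^{a_n}=r^2,\ |\zeta|<1\}.$$
After rotating the coordinates, Lemma \ref{sphere} applies to this equation with $a=2$ and $\sigma=r^2$. It gives a Lagrangian sphere on which $|\zeta|<r+\epsilon<1$. We take this sphere for $E_0$, and the squared norm in these coordinates for $\psi_0$.
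\end{proof}

\section{The third kind is exotic} \label{main_section}

We return to the threefolds of Section \ref{review}.

\begin{theorem} \label{main}
Let $X$ be a Koras-Russell threefold, or more generally a hypersurface \eqref{KR_eq} with the properties (1)--(3). If $X$ is biholomorphic or symplectomorphic to $\C^3$, then it is equivariantly isomorphic to a hypersurface \eqref{first}, or to a hypersurface \eqref{second} with $l\geq 2$.
\end{theorem}

We deduce this from the next two propositions, which are proved in Sections \ref{depth_one} and \ref{higher_depth}.

\begin{prop} \label{prop_one}
If $X$ has depth one, then either it is equivariantly isomorphic to a hypersurface \eqref{first}, or it contains a non-displaceable exact immersed Lagrangian $S^2\times S^1$.
\end{prop}

\begin{prop} \label{prop_two}
Suppose that $X$ has depth at least two, and that every point of $X$ lies in the image of a non-constant polynomial map $\C\to X$. Then $X$ is equivariantly isomorphic to a hypersurface \eqref{second} with $l\geq 2$.
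\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
In either case $X$ is symplectomorphic to $\C^3$. So all its compact subsets are displaceable, and by Theorem \ref{McLean} it is covered by polynomial curves. Apply Proposition \ref{prop_one} or Proposition \ref{prop_two}, according to the depth.
\end{proof}

\subsection{Proof of Proposition \ref{prop_one}} \label{depth_one}
Here $f=\xi+P(f_1)$, where $P=P_1$ has degree $d\geq 2$. The functions $z,t,F_1$ identify $M=\{y=1\}$ with the surface
$$\{t^b-z^a-P(F_1)=0\}\subset\C^3.$$
Since $P(x)=f(x,0)$, the roots of $P$ are simple. So this is a regular level set, and $P$ has a non-zero linear term. By \eqref{congruence},
$$w_0\equiv w_1\equiv w_2\pmod{\Z},\qquad m:=(d-1)w_1\in\Z_{>0}.$$

Recall that $a\,w(z)=w_0$ and $b\,w(t)=w_2$. If $w_0>1$ or $w_2>1$, then Proposition \ref{two_cases}(a) applies with $F=z$ or $F=t$.

Otherwise $w_0,w_1,w_2$ all lie in $(0,1]$ by \eqref{w1}, so they are equal. If $m\geq 2$, then $d-1=m/w_1\geq 2$, and Proposition \ref{two_cases}(b) applies with $F=F_1$.

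If $m=1$, then every exponent $j$ of $P$ satisfies $(j-1)/(d-1)\in\Z$, so $j=1$ or $j=d$. In the coordinates $(F_1,y,z,t)$ the equation of $X$ is
$$t^b=z^a+cF_1+c'yF_1^d,\qquad cc'\neq 0.$$
Rescaling the coordinates gives \eqref{first}. \qed

\subsection{Proof of Proposition \ref{prop_two}} \label{higher_depth}
Now $k\geq 2$. We compare two estimates for the growth of the holomorphic volume form along a family of polynomial curves.

\subsubsection{The holomorphic volume form.}
The form $\Omega=dx\wedge dy\wedge dz/t^{b-1}$ is a constant multiple of the residue form of \eqref{KR_eq}, so it is regular on $X$. For $0\leq j\leq k$, the Jacobian of $(\hat f_j,\hat f_{j+1})$ with respect to $(x,\xi)$ is a homogeneous polynomial. By \eqref{recursion} it equals $\pm1$ at $y=1$. Hence it is $\pm y^{e_j}$, where
\begin{equation} \label{e}
e_j=w_0+w_{k+1}-w_j-w_{j+1}\in\Z_{\geq 0}.
\end{equation}
Up to a non-zero constant, therefore,
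\begin{equation} \label{Omega}
\Omega=\frac{dF_j\wedge dF_{j+1}\wedge dy}{y^{e_j}z^{a-1}t^{b-1}}.
\end{equation}

\subsubsection{Degrees along a family of curves.}
The non-constant polynomial maps $\C\to X$ form countably many algebraic families. By hypothesis one of them dominates $X$. Passing to a general two-dimensional subfamily, we obtain a smooth affine surface $B$ and a dominant morphism $B\times\C\to X$. After shrinking $B$ we may assume that it has \'etale coordinates $b_1,b_2$.

Let $s$ be the coordinate on $\C$. Then $\C[X]\subset\C[B][s]$, and we write $\deg$ for the degree in $s$. It is non-negative on non-zero regular functions, and it extends to rational functions. For a rational $3$-form $g\,\frac{ds}{s}\wedge db_1\wedge db_2$, define the degree to be $\deg g$. Since $\Omega$ pulls back to a non-zero regular form,
$$\deg\Omega\geq 1.$$
On the other hand, the derivations $s\partial_s$, $\partial_{b_1}$ and $\partial_{b_2}$ do not raise degrees. So the degree of $dg_1\wedge dg_2\wedge dg_3$ is at most $\sum\deg g_i$. Put
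$$\eta=\deg y,\qquad \delta_i=\deg F_i+w_i\eta,\qquad\text{so that}\quad \delta_i\geq w_i\eta\geq 0.$$
Since $a,b\geq 2$, the degree of $z^{a-1}t^{b-1}$ is at least $\frac12(\deg F_0+\deg F_{k+1})$. Now \eqref{e} and \eqref{Omega} give, for $0\leq j\leq k$,
\begin{equation} \label{upper}
1\leq\deg\Omega\leq\eta-\tfrac12S_j,\qquad
S_j:=\delta_0+\delta_{k+1}-2\delta_j-2\delta_{j+1}+(w_0+w_{k+1})\eta.
\end{equation}

\subsubsection{A lower bound for $S_j$.}
Put $\kappa_i=(d_i-1)w_i>0$ and $\kappa=\kappa_1+\cdots+\kappa_k$. We show that
\begin{equation} \label{lower}
S_j\geq(\kappa+e_i)\,\eta\quad\text{for some } 0\leq j\leq k \text{ and some } 1\leq i\leq k-1.
\end{equation}

Adjoin an $N$-th root of $y$ to the function field, and extend the valuation $-\deg$. The elements $y^{w_i}F_i$ have degrees $\delta_i$ and satisfy the recursion \eqref{recursion}. The degree of $P_i(y^{w_i}F_i)$ equals $d_i\delta_i$ if $\delta_i>0$, and is at most $0$ if $\delta_i=0$. Hence, for $1\leq i\leq k$,
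\begin{equation} \label{tropical}
d_i\delta_i\leq\max(\delta_{i-1},\delta_{i+1}),\qquad \delta_{i\pm1}\leq\max(\delta_{i\mp1},d_i\delta_i).
\end{equation}
If $\delta_{i-1}<d_i\delta_i$, then $\delta_{i+1}\geq d_i\delta_i>\delta_i$, so the same strict inequality holds at the next index. Thus there is $j\in\{0,\ldots,k\}$ such that
$$\delta_{i-1}\geq d_i\delta_i\quad(1\leq i\leq j),\qquad \delta_{i+1}\geq d_i\delta_i\quad(j<i\leq k).$$
We have $(d_i-1)\delta_i\geq\kappa_i\eta$ and $(d_i-2)\delta_i\geq(\kappa_i-w_i)\eta$. Telescoping gives
\begin{align}
\delta_0-2\delta_i&\geq(\kappa_1+\cdots+\kappa_i-w_i)\,\eta &&(1\leq i\leq j), \label{left}\\
\delta_{k+1}-2\delta_i&\geq(\kappa_i+\cdots+\kappa_k-w_i)\,\eta &&(j<i\leq k). \label{right}
\end{align}

If $1\leq j\leq k-1$, add \eqref{left} for $i=j$ to \eqref{right} for $i=j+1$. This gives $S_j\geq(\kappa+e_j)\eta$.

If $j=0$, then $\delta_2\geq d_1\delta_1$, so $\delta_0\leq\delta_2$ by \eqref{tropical}. Using \eqref{right} for $i=2$, we get
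$$S_0\geq(\delta_{k+1}-2\delta_2)+(\delta_2-2\delta_1)+(w_0+w_{k+1})\eta\geq(\kappa+e_1)\,\eta.$$
The case $j=k$ is symmetric and gives $S_k\geq(\kappa+e_{k-1})\eta$. This proves \eqref{lower}.

\subsubsection{The remaining case.}
By \eqref{upper} and \eqref{lower}, $\kappa+e_i<2$ for some $1\leq i\leq k-1$. By \eqref{congruence}, each sum
$$\kappa_i+\kappa_{i+1}=(d_iw_i-w_{i+1})+(d_{i+1}w_{i+1}-w_i)$$
is a positive integer. This excludes $k\geq 4$.

Suppose that some $P_i$ has a linear term. Then all of $w_0,\ldots,w_{k+1}$ are congruent modulo $\Z$. So each $\kappa_i$ is a positive integer and $\kappa\geq 2$, a contradiction. Hence no $P_i$ has a linear term, and $df_{i+1}=df_{i-1}$ at the origin for all $i$. If $k=3$ this gives $df=d\xi$ at the origin, contrary to property (3). We conclude that
$$k=2,\qquad \kappa_1+\kappa_2=1,\qquad e_1=0.$$

The polynomial $f_2=\xi+P_1(f_1)$ contains the monomial $\xi$, so $w_2\leq w_0$. Also $w_1\leq w_3$ by \eqref{w1}. Since $e_1=0$, we get $w_2=w_0$ and $w_1=w_3$. It follows from \eqref{recursion} that $\nu(P_1(f_1))\geq w_2$ and $\nu(P_2(f_2))\geq w_1$. Write $P_1(v)=\sum c_jv^j$ and $P_2(v)=\sum c'_jv^j$. As $(F_1,y,z,t)$ is a coordinate system on $\C^4$, the functions $F_1,F_2,y,z,t$ identify $X$ with the subvariety of $\C^5$ given by
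$$F_2=z^a+\sum_jc_j\,y^{jw_1-w_2}F_1^j,\qquad F_1=t^b-\sum_jc'_j\,y^{jw_2-w_1}F_2^j.$$
All the exponents of $y$ which occur here are non-negative integers.

The top exponents $d_1w_1-w_2$ and $d_2w_2-w_1$ have sum $\kappa_1+\kappa_2=1$. The two equations have the same shape, so after exchanging them if necessary we may assume that the first top exponent is $0$ and the second is $1$. The first sum then consists of its top term alone, and $w_2=d_1w_1$. In the second sum every exponent $jw_2-w_1$ is now positive, so that sum also consists of its top term alone. Eliminating $F_2$ gives
$$t^b=F_1+c'y\,(z^a+cF_1^{d_1})^{d_2},\qquad cc'\neq0.$$
After rescaling, this is \eqref{second} with $d=d_1$ and $l=d_2\geq 2$. \qed

\subsection{Higher dimensions and suspensions}
The results of Section \ref{Lag} hold in every dimension, and they give the following family of examples.

\begin{corollary} \label{higher}
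Let $n\geq 3$, $d,a_j\geq 2$, $m\geq 1$ and $k_j\geq 0$, with $m+\sum k_j\geq 2$. Then the smooth hypersurface
$$\Big\{x+y^mx^d+\sum_{j=1}^{n-1}y^{k_j}z_j^{a_j}=0\Big\}\subset\C^{n+1}$$
contains a non-displaceable exact immersed Lagrangian $S^{n-1}\times S^1$. It is neither symplectomorphic nor biholomorphic to $\C^n$.
\end{corollary}

\begin{proof}
The equation is homogeneous for $w(x)=m/(d-1)$ and $a_jw(z_j)=k_j+w(x)$. The fiber $\{y=1\}$ has the form \eqref{split}. If some $k_j\geq 1$, apply Proposition \ref{two_cases}(a) with $F=z_j$. Otherwise $m\geq 2$. In that case apply (a) with $F=z_1$ if $d=2$, and (b) with $F=x$ if $d\geq 3$.
\end{proof}

\begin{remark}
The corollary covers the threefolds \eqref{second} with $l=1$. Writing $uv$ as a sum of two squares, it also covers their suspensions $uv=x+y(x^d+z^a)+t^b$. For $(d,a,b)=(2,3,2)$ these are the two varieties of \cite[Conjecture 1.5]{ABP}. That conjecture asks for Floer-theoretically essential immersed Lagrangians. What we have proved is that our Lagrangians bound no holomorphic discs or teardrops and are non-displaceable, together with the holomorphic consequences stated there. We have not computed their Floer cohomology.
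\end{remark}

\end{document}
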